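\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newenvironment{restate}[2]{\par\medskip\noindent\textbf{#1~\ref{#2}.}\ \itshape}{\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}

\title{Balanced Comparisons, Rank Sketches, and\\ Deterministic Set Maxima Faster than Sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given $m$ subsets of $n$ numbers, how many comparisons does it take to find the largest number in every subset? This \emph{set maxima} problem dates to 1980. For $m=n$, a randomized algorithm with $O(n)$ expected comparisons has been known for over thirty years. To our knowledge, no deterministic algorithm was known to improve asymptotically on sorting all $n$ numbers.

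We show that $O(n\log\log n)$ comparisons suffice deterministically. In general we use $O(n\log(2+m/n)+n\log\log n)$ comparisons, and $O(n)$ when $m\le n/\log^2 n$. These bounds are optimal unless $m$ is within a polylogarithmic factor of $n$. We also derandomize \emph{local sorting}, where each edge of a graph must be oriented toward its larger endpoint. For every graph, we meet the information-theoretic bound up to a constant factor and an additive $O(n\log\log n)$. As an application, any partial order can be verified with $O(n\log\log n)$ comparisons.

The proof adapts a dichotomy recently used to find balanced Voronoi partitions: a population of rankings is either split evenly by some comparison, or it agrees on an order that can be checked on consecutive pairs. We apply it to a weighted population of guesses about the input, and obtain a deterministic substitute for a random sample of pivots.
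\end{abstract}

\section{Introduction}\label{sec:intro}

We consider two classic problems about comparisons. In both, $X$ is a set of $n$ elements with an unknown total order. An algorithm may compare any two elements, and its cost is the number of comparisons it makes. All other computation is free, and logarithms are base $2$. The first problem goes back to Graham, Yao, and Yao~\cite{GYY80}.

\begin{definition}[Set Maxima]\label{def:maxima}
Given a family $\cS$ of $m$ nonempty subsets of $X$, determine $\max S$ for every $S\in\cS$.
\end{definition}

Sorting $X$ solves the problem with $O(n\log n)$ comparisons. However, Fredman observed that there are at most $\binom{m+n-1}{n-1}$ possible outputs (see~\cite{GYY80}). So for $m=n$, counting gives only a linear lower bound. Goddard, Kenyon, King, and Schulman~\cite{GKKS93} matched the counting bound with a randomized algorithm that makes $O(n\log(2+m/n))$ comparisons in expectation. Deterministic linear bounds are known for special families, but to our knowledge the following question (see~\cite{BMN92}) has remained open.

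\begin{question}\label{q:maxima}
Is set maxima deterministically easier than sorting? That is, for $m=n$, do $o(n\log n)$ comparisons always suffice?
\end{question}

It is easy to see why randomness helps. If we sort a random sample of $n/\log n$ elements, then a typical set has only $O(\log n)$ elements above its largest sampled element, and the rest can be filtered out cheaply. Against a deterministic algorithm, an adversary makes the sampled elements the smallest ones, and nothing is filtered out. The same obstacle arises in our second problem.

\begin{definition}[Local Sorting]\label{def:local}
Given a graph $G$ with vertex set $X$, determine the larger endpoint of every edge. Comparisons between nonadjacent vertices are allowed.
\end{definition}

The possible outputs are the acyclic orientations of $G$. If there are $a(G)$ of these, then $\log a(G)$ comparisons are needed, and a randomized algorithm matches this up to a constant factor~\cite{GKKS93}. The obvious deterministic algorithms either test every edge or sort $X$. On a $(\log n)$-regular graph both cost $\Theta(n\log n)$, whereas $\log a(G)=\Theta(n\log\log n)$.

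\begin{question}\label{q:local}
How close to $\log a(G)$ can a deterministic local sorting algorithm get?
\end{question}

\subsection{Our Contributions}

Our main result answers Question~\ref{q:maxima} affirmatively.

\begin{theorem}[Deterministic Set Maxima]\label{thm:main}
Set maxima with $n\ge4$ elements and $m$ sets can be solved deterministically with
\[
 O\bigl(n\log(2+m/n)+n\log\log n\bigr)
\]
comparisons. If $m\le n/\log^2 n$, then $O(n)$ comparisons suffice.
\end{theorem}

For $m\le n^2$, the worst case requires $\Omega(n\log(2+m/n))$ comparisons (see Appendix~\ref{app:lower}). So Theorem~\ref{thm:main} is optimal for $m\le n/\log^2n$, and for $m\ge n\log^{\varepsilon}n$ with any fixed $\varepsilon>0$. In between, a gap of at most $O(\log\log n)$ remains. In particular, we do not decide whether $O(n)$ comparisons suffice for $m=n$. We also stress that our bounds count only comparisons: choosing them takes exponential time in our construction.

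For Question~\ref{q:local} we prove:

\begin{theorem}[Deterministic Local Sorting]\label{thm:local}
Every graph $G$ on $n\ge4$ vertices can be locally sorted deterministically with $O(\log a(G)+n\log\log n)$ comparisons.
\end{theorem}

This is optimal for every graph of minimum degree at least $\log^\varepsilon n$. It is also one of two ingredients in Theorem~\ref{thm:main}. The other is a way to shrink the sets at linear cost.

\begin{theorem}[Sparsifying Set Maxima]\label{thm:sparsify}
Let $n\ge2$. With $O(n)$ comparisons, a deterministic algorithm can find for every $S\in\cS$ a subset $S'\subseteq S$ containing $\max S$, such that
\[
 \sum_{S\in\cS}|S'|=O\bigl(m\log n\cdot\log(mn)\bigr).
\]
\end{theorem}

\subsubsection{Placing Elements via Balanced Comparisons}

Both ingredients come from one tool, whose starting point is recent work of Conroy, Daneshvaramoli, Musco, Musco, and Spalding-Jamieson~\cite{CDMMS26} on balanced Voronoi partitions. There, each point of a dataset ranks all points by distance. If no pair splits these rankings evenly, then the rankings mostly agree on one order. A long monotone subsequence of that order can be certified by checking only consecutive pairs and deleting the few points that fail.

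We use this dichotomy as an algorithm. Our population consists of guesses about the unknown order. A balanced comparison settles or refutes a constant fraction of the guesses that matter. When they instead agree on where an element belongs, we check one consecutive pair of a sorted list of pivots, and every success helps that list grow. A few elements end up badly placed, and we delete them and recurse. The geometric results of~\cite{CDMMS26} are not needed.

We cannot afford guesses that are full orders, since there are $n!$ of those. Instead, a guess gives only a range for each rank. Let $r(x)\in\{1,\ldots,n\}$ be the rank of $x$, where the smallest element has rank $1$.

\begin{definition}[Rank Sketch]\label{def:sketch}
A \emph{sketch} $I$ assigns to each $x\in X$ an interval of integers $I(x)=[\alpha(x),\beta(x)]\subseteq[0,n+1]$. It is \emph{valid} if $r(x)\in I(x)$ for all $x\in X$.
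\end{definition}

\begin{definition}[Placement]\label{def:placement}
Let $s=\lceil\log n\rceil$. A \emph{placement} divides $X$ into three kinds of elements.
\begin{itemize}
\item The \emph{pivots} $p_1<\cdots<p_t$ are sorted. We add sentinels $p_0$ and $p_{t+1}$, of ranks $0$ and $n+1$.
\item Each \emph{bucketed} element is known to lie in a specific gap $(p_{j-1},p_j)$. The bucketed elements in a gap form its \emph{bucket}, which has size at most $2s$.
\item Each \emph{loose} element $x$ has known pivots or sentinels $\ell(x)<x<u(x)$.
\end{itemize}
A loose element $x$ is \emph{tight} for a sketch $I$ if $r(\ell(x))$ and $r(u(x))$ both lie in $I(x)$.
\end{definition}

\begin{theorem}[Placement Theorem]\label{thm:placement}
Let $n\ge2$ and $b\ge1$. Let $\cH$ be a known family of at most $2^{bn}$ sketches, at least one of which is valid. With $O(bn)$ comparisons, a deterministic algorithm can compute a placement such that, for every valid $I\in\cH$, all but at most $n/8$ loose elements are tight for $I$.
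\end{theorem}

The guarantee holds for all valid sketches at once. Thus, in the analysis we may choose the sketch \emph{after} seeing the placement, and may even choose it at random. This is how we replace random sampling.

\subsubsection{Applications to Verification}

Kenyon-Mathieu and King~\cite{KK89} studied the cost of testing whether an unknown order is consistent with a given partial order. They gave a randomized bound of $O(n(\log n)^{1/3})$, which~\cite{GKKS93} improves to $O(n)$. We know of no previous deterministic bound below $O(n\log n)$.

\begin{corollary}[Deterministic Verification]\label{cor:verify}
For $n\ge4$, each of the following can be decided deterministically with $O(n\log\log n)$ comparisons: whether the order on $X$ extends a given partial order, and whether a given basis of a given matroid on $X$ has minimum weight.
\end{corollary}

\subsection{Related Work}

\step{Set Maxima for Special Families.} Koml\'os~\cite{Kom85} gave a deterministic linear bound when the sets are paths in a tree, which is the case needed to verify a minimum spanning tree. Bar-Noy, Motwani, and Naor~\cite{BMN92} handled hyperplanes of projective geometries and random families. Liberatore~\cite{Lib98} treated fundamental circuits in certain classes of matroids. For arbitrary families, the closest work to ours is~\cite{GKKS93}, whose plan of filtering elements against sorted pivots we follow. Pettie and Ramachandran~\cite{PR08} reduced the number of random bits needed for both of our problems exponentially, but not to zero.

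\step{Balanced Pairs.} The linear extensions of a partial order that is not a chain always admit a balanced comparison~\cite{KS84}. See~\cite{ACPP26} for recent progress on the constant. Arbitrary sets of orders need not admit one, and in that case their majority relation is transitive, as noted e.g.\ by Eppstein~\cite{Epp14}. The argument of~\cite{CDMMS26} also starts from this fact.

\step{Searching with Weights.} Fredman~\cite{Fre76} showed that an order from a known family $\Gamma$ can be identified with $\log|\Gamma|+2n$ comparisons, by inserting elements with a weighted binary search. Our search step is a variant of his. The difference is that a sketch does not predict the outcome of every comparison, and we usually stop searching before an element is located exactly. To control the damage from stopping early, we increase the weight of the guesses that wanted to continue. This is the reweighting idea of~\cite{LW94,Cla95}. Our buckets are split as in a B-tree~\cite{BM72}.

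\section{Placement via Balanced Comparisons}\label{sec:placement}

We first prove the Placement Theorem. The only outside result we use is that the median of $k$ elements, and the elements on each side of it, can be found deterministically with $O(k)$ comparisons~\cite{BFPRT73}.

\begin{restate}{Theorem}{thm:placement}
Let $n\ge2$ and $b\ge1$. Let $\cH$ be a known family of at most $2^{bn}$ sketches, at least one of which is valid. With $O(bn)$ comparisons, a deterministic algorithm can compute a placement such that, for every valid $I\in\cH$, all but at most $n/8$ loose elements are tight for $I$.
\end{restate}

\begin{proof}
Let $B=\lceil 8(b+3)\rceil$. We start with no pivots and one empty bucket, and process the elements one at a time in any order.

\step{Guesses.} A \emph{guess} is a pair $g=(I,\rho)$, where $I\in\cH$ and $\rho$ assigns a number in $\{1,\ldots,n\}$ to each current pivot. We set $\rho(p_0)=0$ and $\rho(p_{t+1})=n+1$. A guess is \emph{correct} if $I$ is valid and $\rho$ gives the true rank of every pivot. We maintain a set of guesses with positive weights, and write $W$ for their current total weight. Initially there is one guess of weight $1$ for each $I\in\cH$.

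\step{Searching for a Lower Pivot.} To process $x$, define for each guess $g=(I,\rho)$, with $I(x)=[\alpha(x),\beta(x)]$,
\[
 a_g=\min\{j:\rho(p_j)\ge\alpha(x)\}\in\{0,\ldots,t+1\}.
\]
We keep an index $i$ for which $p_i<x$ is known, starting with $i=0$. Call $g$ \emph{unsatisfied} if $a_g>i$, and let $U$ be the total weight of the unsatisfied guesses.

While $U>2^{-B}W$, we perform the following \emph{round}. Let $j>i$ be a weighted median of $a_g$ over the unsatisfied guesses. That is, those with $a_g\le j$ have weight at least $U/2$, and so do those with $a_g\ge j$. Compare $x$ with the consecutive pair $p_{j-1},p_j$. (Comparisons with sentinels are free.)
\begin{enumerate}
\item If $x>p_j$, set $i=j$.
\item If $x<p_{j-1}$, delete all guesses with $a_g\ge j$.
\item If $p_{j-1}<x<p_j$, put $x$ in the bucket of this gap. This ends the search and the processing of $x$.
\end{enumerate}
In Cases 1 and 2 the comparison is balanced, in the sense that $U$ drops by at least half. No correct guess is deleted in Case 2. Indeed, a correct guess with $a_g\ge j$ would give $r(x)<r(p_{j-1})=\rho(p_{j-1})<\alpha(x)$, contradicting validity.

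If the loop ends because $U\le2^{-B}W$, set $\ell(x)=p_i$. Then \emph{reward} every unsatisfied guess by multiplying its weight by $2^B$. This at most doubles $W$.

\step{Searching for an Upper Pivot.} If $x$ was not bucketed, run the mirror image of the search above. It starts from the upper sentinel and uses $\max\{j:\rho(p_j)\le\beta(x)\}$ in place of $a_g$. It either buckets $x$, or sets $u(x)$ and rewards the guesses that remain unsatisfied. In the latter case $x$ is loose.

\step{Splitting Buckets.} When a bucket reaches size $2s+1$, make its median a new pivot. The other elements form two buckets of size $s$. Replace every guess by $n$ copies, one for each possible value of $\rho$ at the new pivot, and give each copy a $1/n$ fraction of the weight. This leaves $W$ unchanged.

After the first split, every bucket has at least $s$ elements, so $t\le n/s$ at all times. Hence the splits cost $O(n)$ comparisons in total, and $n^t\le2^{st}\le2^n$.

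\step{Tracking the Weight.} Fix a valid $I\in\cH$. At all times there is exactly one correct guess with sketch $I$. Suppose it is rewarded $N$ times in total. Its final weight is then $2^{BN}n^{-t}\ge2^{BN-n}$. On the other hand, there are at most $2n$ searches, and each at most doubles $W$. So the final total weight satisfies
\begin{equation}\label{eq:weight}
 2^{BN-n}\le W_{\mathrm{end}}\le2^{(b+2)n}.
\end{equation}

\step{Counting Elements That Are Not Tight.} By \eqref{eq:weight}, $N\le(b+3)n/B\le n/8$. Let $x$ be a loose element for which the correct guess $g$ was rewarded in neither search. At the end of the first search we had $a_g\le i$, so
\[
 \alpha(x)\le r(p_{a_g})\le r(\ell(x))<r(x)\le\beta(x).
\]
Symmetrically, $r(u(x))\in I(x)$. Thus $x$ is tight for $I$, and at most $n/8$ loose elements are not.

\step{Counting Comparisons.} Consider a search with $\tau\ge1$ rounds. Let $W'$ be the total weight at its start, and $W''\le W'$ the total weight at its end, before any reward. When the last round begins, $U$ has been halved $\tau-1$ times and still exceeds $2^{-B}W''$. So $2^{-(\tau-1)}W'>2^{-B}W''$, which gives
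\[
 \tau\le1+B+\log(W'/W'').
\]
This also holds for $\tau=0$. The total weight starts at no more than $2^{bn}$, is at most doubled at most $2n$ times, and ends at no less than $2^{-n}$ by \eqref{eq:weight}. Therefore the terms $\log(W'/W'')$ sum to at most $(b+3)n$ over all searches. Altogether there are at most $2n(1+B)+(b+3)n=O(bn)$ rounds, each with at most two comparisons.
\end{proof}

\section{Bounds for Set Maxima and Local Sorting}\label{sec:bounds}

We now apply Theorem~\ref{thm:placement} to two different families of sketches. The first, in Section~\ref{sec:sparsify}, shrinks the sets. The second, in Section~\ref{sec:local}, locally sorts sparse graphs. Section~\ref{sec:combine} combines the two.

\subsection{Sparsifying the Sets}\label{sec:sparsify}

A placement gives each set a lower bound on its maximum. Suppose that many elements exceed many of these bounds. Then a few random sets already witness this for most of those elements. Listing these few sets is cheap, and yields a valid sketch for which too many elements are not tight. This argument lets us deal with all but a quarter of the elements.

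\begin{lemma}[One Round of Sparsification]\label{lem:round}
Let $\lambda=\log(m(n+1))$. With $O(n)$ comparisons, a deterministic algorithm can find $Y\subseteq X$ and subsets $K_S\subseteq S$ such that $|Y|\le n/4$, $\sum_{S\in\cS}|K_S|=O(m\lambda)$, and $\max S\in K_S\cup Y$ for every $S\in\cS$.
\end{lemma}

\begin{proof}
If $n\le\lambda$, take $Y=\emptyset$ and $K_S=S$. Otherwise $n\ge2$, and we let
\[
 q=\lfloor n/\lambda\rfloor\ge\frac{n}{2\lambda}
 \qquad\text{and}\qquad
 k=\lceil m/q\rceil.
\]

\step{The Sketches.} Choose a list of pairs $(S_1,\rho_1),\ldots,(S_q,\rho_q)$ with $S_i\in\cS$ and $\rho_i\in\{1,\ldots,n+1\}$, and a subset $A\subseteq S_1\cup\cdots\cup S_q$. These define the sketch with $\beta(x)=n+1$ for all $x$, and
\begin{equation}\label{eq:alpha}
 \alpha(x)=
 \begin{cases}
  \min\{\rho_i: x\in S_i\}&\text{if }x\in A,\\
  0&\text{otherwise.}
 \end{cases}
\end{equation}
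Let $\cH$ contain all such sketches. Then $|\cH|\le2^{\lambda q}\cdot2^n\le2^{2n}$, and taking $A=\emptyset$ gives a valid one. Compute a placement using Theorem~\ref{thm:placement} with $b=2$.

\step{Filtering.} Extend $\ell$ to all of $X$: a pivot $x$ has $\ell(x)=x$, and an element bucketed in $(p_{j-1},p_j)$ has $\ell(x)=p_{j-1}$. Define the \emph{threshold} of $S$ as
\[
 \theta_S=\max_{x\in S}\ell(x)\le\max S.
\]
Thresholds are pivots or sentinels, so we can compute and order them without further comparisons. We put an element $x\in S$ into $K_S$ as follows.
\begin{itemize}
\item If $x$ is a pivot or is bucketed, keep it in $K_S$ only when $\ell(x)=\theta_S$. Otherwise $x<\theta_S$. This keeps at most $2s+1$ elements per set.
\item If $x$ is loose and lies in fewer than $k$ sets, keep it in all of them.
\item Otherwise, list the sets containing $x$ by increasing threshold, and compare $x$ with the threshold of the $k$th one. If $x$ is larger, put it in $Y$. If $x$ is smaller, keep it in the first $k-1$ sets. For every other set $S$ containing it, $x<\theta_S$.
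\end{itemize}
This takes at most $n$ comparisons. Every element of $S$ outside $K_S\cup Y$ is smaller than $\theta_S$, so $\max S\in K_S\cup Y$. Moreover,
\[
 \sum_{S\in\cS}|K_S|\le m(2s+1)+n(k-1)\le m(2s+1)+2m\lambda=O(m\lambda).
\]

\step{Bounding $|Y|$.} Say that $S$ \emph{exposes} $x$ if $x\in S$ and $x>\theta_S$. Each $x\in Y$ is exposed by at least $k$ sets. If we draw $S_1,\ldots,S_q$ independently and uniformly from $\cS$, then none of them exposes $x$ with probability at most $(1-k/m)^q\le1/e$. So we can fix $S_1,\ldots,S_q$ such that the set $A$ of elements of $Y$ exposed by at least one of them has $|A|\ge|Y|/2$.

Let $\rho_i=r(\theta_{S_i})+1$, and let $I\in\cH$ be the resulting sketch \eqref{eq:alpha}. If $S_i$ exposes $x\in A$, then $\alpha(x)\le\rho_i\le r(x)$. Hence $I$ is valid. However, every $S_i$ containing $x\in A$ has $\theta_{S_i}\ge\ell(x)$, and so $\alpha(x)>r(\ell(x))$. Thus the elements of $A$ are loose and not tight for $I$. Theorem~\ref{thm:placement} gives $|A|\le n/8$, and so $|Y|\le n/4$.
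\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
Let $X_0=X$. While $X_i$ is nonempty, apply Lemma~\ref{lem:round} to the nonempty sets $S\cap X_i$ on ground set $X_i$, and let $X_{i+1}$ be the resulting set $Y$. (Stop if all the sets $S\cap X_i$ are empty.) Let $S'$ be the union of the subsets kept from $S$ in all rounds.

If $\max S\in X_i$, then it is also the maximum of $S\cap X_i$, so it is either kept or passed to $X_{i+1}$. Hence $\max S\in S'$. Since $|X_i|\le n/4^i$, there are $O(\log n)$ rounds and $O(n)$ comparisons in total. Each round adds $O(m\log(mn))$ to $\sum_S|S'|$.
\end{proof}

\subsection{Local Sorting}\label{sec:local}

For local sorting, we would like a sketch that gives adjacent vertices disjoint intervals. Such sketches can be too numerous: for a perfect matching, they amount to locating each edge in the global order. The next lemma shows that there is a small family if we allow exceptions inside small components.

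\begin{lemma}[Separating Sketches]\label{lem:separate}
Let $G$ have $n\ge2$ vertices and at most $dn$ edges, where $d\ge\max\{\log n,2\}$. There is a family of $2^{O(n\log d)}$ sketches, depending only on $G$, with the following property. For every order on $X$, it contains a valid sketch $I$ such that the edges $xy$ of $G$ with $I(x)\cap I(y)\ne\emptyset$ form a graph whose components have at most $s=\lceil\log n\rceil$ vertices.
\end{lemma}

We defer its proof to Section~\ref{sec:separate}, and first use it to bound the cost in terms of the number of edges.

\begin{lemma}[Local Sorting by Edge Density]\label{lem:density}
Let $d\ge\max\{\log n,2^{11}\}$. A graph $G$ with $n$ vertices and at most $dn$ edges can be locally sorted deterministically with $O(n\log d)$ comparisons.
\end{lemma}

\begin{proof}
Let $T(n,d)$ be the worst-case cost of the algorithm below. If $n\le d$, it simply sorts $X$, so assume $n>d$. We will use two estimates. First, sorting disjoint groups of size at most $2s$ costs $O(n\log s)=O(n\log d)$. Second, if each vertex performs a binary search in a sorted list of some of its neighbors, then by concavity the total cost is at most
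\[
 \sum_{x\in X}\lceil\log(\deg(x)+1)\rceil\le n+n\log(2d+1)=O(n\log d).
\]

\step{Edges at Pivots and Bucketed Vertices.} Apply Theorem~\ref{thm:placement} to the family of Lemma~\ref{lem:separate}, with $b=O(\log d)$. Then sort each bucket, so that the pivots and bucketed vertices form one sorted list. Each loose vertex performs a binary search among its neighbors in this list. This orients every edge that has an endpoint that is not loose.

\step{Edges Between Loose Vertices.} An edge between loose vertices $x$ and $y$ is already oriented if $u(x)\le\ell(y)$ or $u(y)\le\ell(x)$. Call it \emph{open} otherwise. Let $I$ be the valid sketch from Lemma~\ref{lem:separate}. If both ends of an open edge $xy$ are tight for $I$, then $I(x)\cap I(y)\neq\emptyset$. So after deleting the at most $n/8$ loose vertices that are not tight, the open edges form components of size at most $s$.

The algorithm does not know $I$, but it knows the open edges. By exhaustive search it finds \emph{some} set $Z_1$ of at most $n/8$ vertices whose deletion leaves them in components of size at most $s$. It sorts each of these components. Now every unoriented edge has an endpoint in $Z_1$.

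\step{Edges at Deleted Vertices.} Let $Z$ consist of $Z_1$ and all vertices of degree greater than $16d$. There are at most $n/8$ of the latter, so $|Z|\le n':=\lfloor n/4\rfloor$. Form a graph $G'$ on $Z$ by joining two vertices if they are adjacent in $G$ or have a common neighbor outside $Z$. Since $n'\ge n/8$ and $d\ge2^{11}$, its number of edges is at most
\[
 dn+n\cdot\frac{(16d)^2}{2}\le129d^2n\le d^3n'.
\]
Pad $G'$ to $n'$ vertices with isolated dummy elements, treated as larger than all others, and locally sort it recursively. This orients the edges of $G$ inside $Z$. It also sorts the neighbors in $Z$ of each vertex outside $Z$, because they form a clique in $G'$. One more binary search per vertex orients all remaining edges.

For an absolute constant $C$, which also covers the case $n\le d$, we have shown
\[
 T(n,d)\le Cn\log d+T(\lfloor n/4\rfloor,d^3).
\]
By induction on $n$, $T(n,d)\le Cn\log d+4C\cdot\frac n4\cdot3\log d=4Cn\log d$.
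\end{proof}

To obtain a bound for each individual graph, we group the edges by degree.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $D_0=\max\{\log n,2^{11}\}$ and $D_i=D_{i-1}^2$. Let $V_0=X$, and for $i\ge1$ let $V_i$ be the set of vertices of degree greater than $D_{i-1}$. Charge each edge to an endpoint $x$ of smaller degree, and put the edge in class $i$ for the least $i$ with $\deg(x)\le D_i$. The edges of class $i$ lie inside $V_i$, and there are at most $D_i|V_i|$ of them. By Lemma~\ref{lem:density}, we can orient them with $O(|V_i|\log D_i)$ comparisons.

Class $0$ costs $O(n\log\log n)$. The numbers $\log D_i$ double at each step, so a vertex $x$ contributes at most $4\log(\deg(x)+1)$ to $\sum_{i\ge1}|V_i|\log D_i$. Finally, $\sum_x\log(\deg(x)+1)\le2\log a(G)$ by Lemma~\ref{lem:orientations} in Appendix~\ref{app:lower}.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:separate}}\label{sec:separate}

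The idea is to locate each vertex only as precisely as is needed to cut it off from any large connected piece of the graph. One step earlier, it was still attached to such a piece. So the vertices of that piece can share the cost of writing down a single rank.

\begin{proof}[Proof of Lemma~\ref{lem:separate}]
Let $h=\lceil\log(n+2)\rceil$, and consider the binary tree of dyadic subintervals of $[0,2^h-1]$. Fix an order on $X$. For a dyadic interval $v$, let $G[v]$ be the subgraph induced by the vertices with rank in $v$. Call a component \emph{large} if it has more than $s$ vertices.

Let $v(x)$ be the largest dyadic interval containing $r(x)$ such that the component of $x$ in $G[v(x)]$ is not large. It exists, since the singleton $\{r(x)\}$ qualifies. Set $I(x)=v(x)\cap[0,n+1]$, which gives a valid sketch. Our family consists of the sketches obtained in this way from all orders on $X$.

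\step{Separation.} Let $xy$ be an edge with $I(x)\cap I(y)\neq\emptyset$. Intersecting dyadic intervals are nested, so we may assume $v(y)\subseteq v(x)$. Then $y$ lies in the component of $x$ in $G[v(x)]$, which is not large. By maximality, $v(y)=v(x)$. So $v(\cdot)$ is constant along any path of such edges, and the path stays within one component that is not large. This is the required property.

\step{Anchors.} It remains to bound the number of sketches. We build a forest $F$ in $G$, each tree of which contains exactly one vertex called its \emph{anchor}. Starting with $F$ empty, process the dyadic intervals from the leaves up. For each large component $C$ of $G[v]$, do the following. If no vertex of $C$ is in $F$ yet, add one of them as a new anchor. Then add the remaining vertices of $C$ one at a time, attaching each by an edge to a vertex of $C$ that is already in $F$. This is possible because $C$ is connected.

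By induction, after $C$ is processed, the anchor of every vertex of $C$ lies in $C$. Indeed, a vertex of $C$ that was already in $F$ belongs to a large component for a child of $v$, and that component is contained in $C$. A newly attached vertex inherits its anchor from a vertex of $C$.

If $v(x)$ is not the root, then $x$ is added to $F$ when the parent of $v(x)$ is processed. So \emph{the rank of the anchor of $x$ lies in the parent of $v(x)$}. Also, each time an anchor is created, more than $s$ vertices enter $F$. So there are at most $n/s$ anchors.

\step{Counting.} The sketch is determined by the following data.
\begin{itemize}
\item The edges of $F$. There are at most $\sum_{i\le n}\binom{\lfloor dn\rfloor}{i}\le(ed)^n$ choices.
\item The set of anchors and their ranks. There are at most $2^n\cdot n^{n/s}\le4^n$ choices.
\item For each $x$, the height of $v(x)$ and whether it is a left or right child. There are at most $(2h+2)^n$ choices.
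\end{itemize}
To see this, note that the height tells us whether $v(x)$ is the root. If it is not, then its parent is the dyadic interval of the next height that contains the rank of the anchor of $x$, and the last bit picks the child. Since $h\le d+2$, the total number of choices is $2^{O(n\log d)}$.
\end{proof}

\subsection{Combining the Two Bounds}\label{sec:combine}

\begin{restate}{Theorem}{thm:main}
Set maxima with $n\ge4$ elements and $m$ sets can be solved deterministically with $O(n\log(2+m/n)+n\log\log n)$ comparisons. If $m\le n/\log^2 n$, then $O(n)$ comparisons suffice.
\end{restate}

\begin{proof}
If $m\ge n^2$, sort $X$. Otherwise, apply Theorem~\ref{thm:sparsify} to obtain sets $S'$ with the same maxima and total size $M=O(m\log^2n)$. If $m\le n/\log^2n$, then $M=O(n)$, and we finish by scanning each $S'$.

In general, let $c=\lceil M/n\rceil$, and cut each $S'$ into $\lceil|S'|/c\rceil$ blocks of size at most $c$. Let $G$ join two elements whenever they share a block. Then $G$ has at most $Mc\le c^2n$ edges. Apply Lemma~\ref{lem:density} with $d=\max\{c^2,\log n,2^{11}\}$, for which
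\[
 \log d=O\bigl(\log(2+m/n)+\log\log n\bigr).
\]
This determines the maximum of every block. Scanning the block maxima of each set takes a further $\sum_S(\lceil|S'|/c\rceil-1)\le M/c\le n$ comparisons.
\end{proof}

\section{Applications to Verification}\label{sec:verify}

Both verification problems in Corollary~\ref{cor:verify} are instances of set maxima with at most $n$ sets.

\begin{proof}[Proof of Corollary~\ref{cor:verify}]
The order on $X$ extends a partial order $\preceq$ if and only if each $y\in X$ is the maximum of $\{x:x\preceq y\}$. When the elements of a matroid have distinct weights, a basis has minimum weight if and only if every element outside it is the heaviest element of its fundamental circuit. (Equal weights can be broken in favor of basis elements, and then by index.) In each case, apply Theorem~\ref{thm:main} with $m\le n$.
\end{proof}

\appendix

\section{Counting Lower Bounds}\label{app:lower}

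The two bounds in this appendix are known (see~\cite{GKKS93}). We give short proofs to keep the paper self-contained.

\begin{lemma}[Number of Acyclic Orientations]\label{lem:orientations}
Every graph $G$ satisfies $\log a(G)\ge\frac12\sum_x\log(\deg(x)+1)$.
\end{lemma}

\begin{proof}
Add the vertices one at a time, and suppose that $x$ has $d_x$ neighbors among the earlier vertices. Each acyclic orientation of the earlier vertices extends in at least $d_x+1$ ways: take a topological order, and insert $x$ into any of the $d_x+1$ gaps formed by these neighbors. So $\log a(G)\ge\sum_x\log(d_x+1)$.

If the vertices are added in uniformly random order, then $d_x+1$ is uniform on $\{1,\ldots,k\}$ with $k=\deg(x)+1$. Since $k!\ge k^{k/2}$, the expectation of $\log(d_x+1)$ is $\frac1k\log k!\ge\frac12\log k$. Taking expectations gives the lemma.
\end{proof}

\begin{lemma}[Lower Bound for Set Maxima]\label{lem:lower}
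For $n\ge2$ and $1\le m\le n^2$, some family of at most $m$ sets requires $\Omega(n\log(2+m/n))$ comparisons.
\end{lemma}

\begin{proof}
If $m\le n$, the single set $X$ requires $n-1$ comparisons. Otherwise let $g=\lceil m/n\rceil$, so $2\le g\le n$. Form $\lfloor n/g\rfloor$ disjoint groups of size $g$, and let $\cS$ consist of all pairs within a group. There are at most $n(g-1)/2\le m$ such pairs. Their maxima determine the order of every group, so at least $\lfloor n/g\rfloor\log g!=\Omega(n\log g)$ comparisons are needed.
\end{proof}

\end{document}
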